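# Memory, Communication and Sample Trade-offs for Ill-Conditioned Distributed Estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies what a network loses by estimating recursively, that is, by keeping and exchanging vectors where an oracle would keep a matrix. The workers observe a parameter $\theta\in\mathbb R^M$ through i.i.d. Gaussian regressors whose unknown covariance has condition number at most $\kappa$. The oracle least squares estimator is accurate after $2M+1$ samples. We prove that every estimator whose state has at most $M^{2-\varepsilon}$ bits needs $\Omega(M\kappa^{1/14})$ samples to reach even constant accuracy, for all $\kappa$ between an absolute constant and $M^{\varepsilon/2000}$. Computation and communication inside the network are unrestricted. This establishes the polynomial dependence on the condition number conjectured by Sharan, Sidford and Valiant, for memory $M^{2-\varepsilon}$ and inverse-polynomial noise. The same proof covers several passes over the data, and workers with unlimited memory but bounded messages. It rests on a round elimination argument that tolerates heavily overlapping knowledge and loses only an additive term per round.

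**Keywords:** Distributed Estimation, Recursive Estimation, Memory–Sample Trade-offs, Communication Complexity, Linear Regression

## 1. Introduction

Networks of small sensing devices estimate recursively. Each worker holds one vector, corrects it with its newest sample, and mixes it with the vectors of its neighbors. Consensus+innovations and diffusion estimators have this form (Kar and Moura, 2011; Cattivelli and Sayed, 2010). Their usual justification is asymptotic: the mean square error (MSE) decays as $1/t$, like that of an oracle holding all the data. Sahu, Jakovetic and Kar (2018) showed that this rate survives when transmissions become increasingly rare. They also observed that their recursion needs a gain matrix, built from global model information, to match the oracle's covariance.

An asymptotic rate does not say how much data must arrive before the estimate is useful. When the noise is small, the oracle needs about $2M$ samples however the regressors are conditioned, but it stores an $M\times M$ matrix. The worst-case guarantees of known estimators with a vector-sized state all grow polynomially with the condition number. It is natural to ask whether a better recursion, or more communication, can close this gap. For a single processor, Sharan, Sidford and Valiant (2019) conjectured that no algorithm with subquadratic memory can.

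Our contributions are as follows.

We prove that the gap cannot be closed. With $M^{2-\varepsilon}$ bits of state in the whole network, constant accuracy requires $M^{1+\Omega(\varepsilon)}$ samples on a family of Gaussian models that the oracle solves with $2M+1$ samples.

We obtain this from a communication lower bound. If no worker holds more than $M/8$ samples, then $\Omega(\kappa^{1/14})$ transmissions of nearly quadratic length are necessary, however many workers there are.

We develop a method for eliminating rounds when the speakers share almost all of their knowledge. A direct elimination loses a multiplicative factor per round and so handles only logarithmically many rounds. Ours loses an additive term, which is what makes the bound polynomial.

Section 2 describes the model and reviews related work. Section 3 constructs the hard instances, Section 4 states the results, and Section 5 concludes. All proofs are in the Appendix.

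## 2. Problem Setup: Motivation and Preliminaries

At time $t$, worker $n\in\{1,\dots,N\}$ observes a regressor $h_n(t)\in\mathbb R^M$ and the scalar
$$y_n(t)=h_n(t)^\top\theta+\gamma_n(t).$$
The regressors vary with time, as in the real-data experiments of Sahu et al. (2018).

**Assumption M1.** *The samples are i.i.d. across workers and time. The regressor has law $\mathcal N(0,\Gamma)$ with $\kappa^{-1}I\preceq\Gamma\preceq I$. The noise is independent of the regressor, centered and Gaussian, with standard deviation at most $1/\kappa$. Finally, $\|\theta\|\le1$.*

We write $\mathcal P(M,\kappa)$ for this family of laws. Neither $\theta$ nor $\Gamma$ is known to the workers.

Throughout, $C$ and $c$ denote positive absolute constants that may change between occurrences. The symbol $\|\cdot\|$ denotes the Euclidean or operator norm, $\|\cdot\|_F$ the Frobenius norm, and $I(\cdot\,;\cdot)$ mutual information in nats.

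### 2.1 Motivation and Related Work

Earlier lower bounds fall into two groups.

The first group limits memory. Steinhardt, Valiant and Wager (2016) asked how memory affects sample complexity, and Raz (2016) proved a sharp trade-off for parity learning. The closest work is that of Sharan et al. (2019). For isotropic Gaussian regressors, they show that subquadratic memory forces $\Omega(M\log\log(1/\epsilon))$ samples for error $\epsilon$. They conjecture that with ill-conditioned regressors, even constant error needs either quadratic memory or $M\cdot\mathrm{poly}(\kappa)$ samples. Dagan, Kur and Shamir (2019) prove quadratic space bounds for solving a given linear system in one pass, which do not address the value of further fresh samples. Marsden, Sharan, Sidford and Valiant (2022) prove memory–query trade-offs for nonsmooth convex functions. We know of no earlier polynomial sample gap for linear regression at constant accuracy.

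The second group limits communication or queries. Braverman et al. (2016) and Braverman et al. (2024) give information-theoretic bounds for problems such as mean estimation and the coin problem. The multi-round bounds of Arjevani and Shamir (2015) and Lee et al. (2017) depend polynomially on the condition number, but restrict the algorithm to span-type operations. Braverman et al. (2020) treat matrix–vector queries. We make no structural assumption on the estimator.

Our intermediate problem is a noisy, linear-algebraic version of pointer chasing (Nisan and Wigderson, 1993) in the number-on-the-forehead model. For the discrete problem, the bound of Viola and Wigderson (2009) deteriorates quickly with the number of players. Linearity and independent noise let us handle polynomially many.

Several tools in the proof are borrowed. We use the energy increment argument of Frieze and Kannan (1999), and conditionally independent posterior samples as in Montanari (2008). We bound bias by mutual information as in Russo and Zou (2016). Lemma A.1 is in the spirit of the lemma of Chang (2002).

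### 2.2 Preliminaries: Oracle and Distributed Estimation

**Oracle estimation.** With $T=2M+1$ samples, ordinary least squares satisfies
$$\mathbb E\|\widehat\theta-\theta\|^2=\frac{\operatorname{Var}(\gamma)\operatorname{tr}\Gamma^{-1}}{T-M-1}\le\frac1\kappa$$
on all of $\mathcal P(M,\kappa)$.

**Recursive estimation.** A *recursive estimator with $B$ bits* is any scheme in which the joint state of the network takes at most $2^B$ values between time steps. The new state is an arbitrary function of the time, the old state, the $N$ new samples and a random seed. The estimate is a function of the final state and the seed. Communication within a time step is free.

Averaged stochastic gradient descent keeps $O(M)$ numbers and has the oracle's asymptotic covariance (Polyak and Juditsky, 1992). Its accelerated version reaches constant accuracy on $\mathcal P(M,\kappa)$ with $M\sqrt\kappa$ samples, up to logarithmic factors (Jain et al., 2018).

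**Communication.** Put $\nu=\lfloor M/8\rfloor$. In a *protocol with $L$ turns*, there are arbitrarily many workers, each with a batch of $\nu$ samples and unlimited memory. In turn $r<L$, worker $n_r$ broadcasts a message with at most $2^B$ possible values. The message is computed from its batch, the earlier messages and a shared random seed. In turn $L$, worker $n_L$ outputs the estimate from the same kind of information.

A worker may speak many times. The schedule $n_1,\dots,n_L$ may be random but is independent of the data, like the randomized schedule of Sahu et al. (2018).

**Assumption M2.** *For a sufficiently large absolute constant $\kappa_0$, we have $\kappa\ge\kappa_0$ and $\kappa^{1000}\le M^2/(B+M)$.*

## 3. A Relay Problem Hidden in Linear Regression

Call a $D\times D$ matrix *standard* if its entries are i.i.d. $\mathcal N(0,1/D)$. Let $U_1,\dots,U_L$ be independent standard matrices, called *links*. Fix a unit vector $v_0$ and put $v_j=U_jv_{j-1}$.

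**The relay problem.** Fix a schedule $n_1,\dots,n_L$ with $n_j\ne n_{j+1}$. For each $j$ such that $n\ne n_j$, worker $n$ holds the *view*
$$X_{n,j}=U_j+\sigma Z_{n,j},$$
where the $Z_{n,j}$ are further independent standard matrices. Worker $n_j$ has no view of link $j$. The workers speak in order, using shared randomness. Worker $n_L$ outputs a vector $\widehat v$ in the unit ball, and the goal is to make $\mathbb E\langle\widehat v,v_L\rangle$ large.

**Remark 3.1.** With one more turn and small $\sigma$ the problem is easy, because the speaker of turn $j+1$ can apply link $j$. The difficulty for a lower bound is that each link is known to almost everyone. A speaker may encrypt facts about one link with a key taken from another, and a later speaker may decrypt them. The links are therefore dependent given the messages.

**The hard instances.** Let $C_1$ be the absolute constant of Lemma A.3. Set
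$$L=\Big\lfloor\frac{\kappa^{1/14}}{2C_1}\Big\rfloor,\quad G=C_1L,\quad K=800\sqrt L,\quad \eta=\frac1\kappa,\quad D=\Big\lfloor\frac M{2(L+1)}\Big\rfloor .$$
Split $\mathbb R^M$ into blocks $0,\dots,L$ of dimension $D$ and one block $*$ of dimension $D'=M-(L+1)D\ge M/2$. Draw *masks* $W_1,\dots,W_L\in\mathbb R^{D'\times D}$ with i.i.d. $\mathcal N(0,1/D)$ entries. Define $\Phi\in\mathbb R^{M\times M}$ by
$$(\Phi x)_0=x_0,\qquad(\Phi x)_j=x_j-U_jx_{j-1},\qquad(\Phi x)_*=x_*-K\sum_{j=1}^LW_jx_{j-1}.$$
The solution $\theta^0$ of $\Phi\theta^0=(v_0,0,\dots,0)$ has $\theta^0_j=v_j$.

Let $\Lambda$ be the diagonal matrix equal to $G^{-2}$ on block $L$ and to $1$ elsewhere. One sample is generated from independent $\xi,z\sim\mathcal N(0,I_M)$ by
$$h=\frac{\Lambda(\Phi^\top\xi+\eta z)}{2G},\qquad y=\frac{\langle\xi_0,v_0\rangle}{8G^3}.\tag{1}$$
Given $\Phi$, the pair $(h,y)$ is jointly Gaussian, so it follows a linear model with independent Gaussian noise.

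**Remark 3.2.** Link $j$ enters a sample only through $U_j^\top\xi_j+KW_j^\top\xi_*$. One batch has fewer than $D'$ samples, so the mask hides almost all of $U_j$ from it. The oracle pools several batches and cancels the mask. This is how a missing view arises from identically distributed data.

## 4. Main Results

The first result bounds the sample complexity of recursive estimation.

**Theorem 4.1.** *Let Assumption M2 hold and let $N\le M/8$. Consider any recursive estimator with $B$ bits that runs for $t$ time steps, where*
$$Nt\le c\,M\kappa^{1/14}.$$
*Then there is a law in $\mathcal P(M,\kappa)$ under which $\mathbb P(\|\widehat\theta-\theta\|\le1/10)\le1/10$.*

The case $N=1$ is the ordinary streaming model. Suppose $B\le M^{2-\varepsilon}$ with $0<\varepsilon\le1$. Then Assumption M2 holds for all $\kappa_0\le\kappa\le M^{\varepsilon/2000}$. At the upper end of this range, the estimator needs $\Omega(M^{1+\varepsilon/28000})$ samples for constant accuracy. The oracle reaches MSE $M^{-\varepsilon/2000}$ with $2M+1$ samples.

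Allowing a larger condition number at the same noise level only enlarges the family. Hence, for any fixed $A$ and $\kappa\le M^A$, the sample complexity is $\Omega(M\kappa^{c(\varepsilon,A)})$ with $c(\varepsilon,A)>0$. This is the conjectured polynomial dependence.

The theorem also covers any network of at most $M^{1-\varepsilon}$ workers that each keep a vector at logarithmic precision, whatever the graph and however often they communicate.

Theorem 4.1 follows from a bound on the number of transmissions.

**Theorem 4.2.** *Let Assumption M2 hold. For every protocol with at most $L=\lfloor\kappa^{1/14}/(2C_1)\rfloor$ turns, there is a law in $\mathcal P(M,\kappa)$ under which $\mathbb P(\|\widehat\theta-\theta\|\le1/10)\le1/10$.*

A batch may be read repeatedly in such a protocol. So an algorithm with $B$ bits that makes $p$ passes over $T$ samples also fails unless $p\lceil T/\nu\rceil>L$.

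The core of both theorems is the following bound for the relay problem.

**Theorem 4.3.** *Let $Q\ge L$ exceed a sufficiently large absolute constant, and let $\sigma=Q^{-12}$. Suppose that the messages in the relay problem jointly take at most $e^b$ values, where $b+D\le D^2Q^{-800}$. Then*
$$\mathbb E\langle\widehat v,v_L\rangle\le C/Q.$$
*This remains true if all workers are first given one bit that depends arbitrarily on all the random variables.*

Table 1 summarizes the trade-off. We have not optimized the exponents.

*Table 1: State size and samples for constant accuracy on $\mathcal P(M,\kappa)$.*

| Estimator | State | Samples |
|---|---|---|
| Oracle least squares | $O(M^2)$ numbers | $2M+1$ |
| Accelerated stochastic gradient | $O(M)$ numbers | $\widetilde O(M\kappa^{1/2})$ |
| Any estimator, under M2 | up to $M^2\kappa^{-1000}-M$ bits | $\Omega(M\kappa^{1/14})$ |

## 5. Conclusion

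An estimator with a subquadratic state can share the oracle's asymptotic rate. We have shown that it must still consume polynomially more data before it becomes accurate, and that communication does not remove this delay.

Our result falls short of the strongest form of the conjecture in two respects. It allows memory $M^2/\mathrm{poly}(\kappa)$, whereas one would like a fixed fraction of $M^2$. It also uses noise of inverse-polynomial size and does not cover exact labels. The optimal exponent of $\kappa$, which lies between $1/14$ and $1/2$, remains open.

## Appendix A.

**Proof sketch of Theorem 4.3.** We remove the turns from last to first, and give the workers a short hint at each removal. The last speaker has no view of the last link, so its output depends on that link only through the earlier speakers' noisy views. We let those speakers publish whatever they can predict about the output and about the input of the link. What remains is a bilinear term, bounded by the *product* of two small predictabilities. Their prediction of the output can then replace the output.

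**Proof sketch of Theorem 4.2.** A change of variables isolates a copy of link $j$ that is independent of the batch of worker $n_j$. Workers in the relay problem can then generate the samples (1) exactly.

We use four standard facts.

**(F1)** For a standard $U$ and a fixed $A$, we have $\mathbb E\|AU\|\le\|A\|+\|A\|_F/\sqrt D$ (Halko et al., 2011, Proposition 10.1). A product of independent standard matrices has expected squared Frobenius norm $D$. So by induction, a product of $i$ of them has expected norm at most $i+1$. Also $\operatorname{Var}\|U\|\le1/D$ by the Gaussian Poincaré inequality.

**(F2)** Consider a $p\times q$ matrix with i.i.d. $\mathcal N(0,1)$ entries. Its norm has mean at most $\sqrt p+\sqrt q$ and exceeds $\sqrt p+\sqrt q+u$ with probability at most $e^{-u^2/2}$. If $p\ge q$, its least singular value is below $\sqrt p-\sqrt q-u$ with probability at most $e^{-u^2/2}$ (Davidson and Szarek, 2001, Theorem II.13).

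**(F3)** If $Z$ has i.i.d. $\mathcal N(0,s^2)$ entries, then $\mathbb E\|\mathbb E[Z|J]\|_F^2\le2s^2I(Z;J)$. Indeed, a law with mean $\mu$ has relative entropy at least $\|\mu\|_F^2/(2s^2)$ with respect to the law of $Z$.

**(F4)** If $J$ is a function of $(Z,T)$ or of $(\Omega,T)$, then $I(Z;\Omega|T,J)\le I(Z;\Omega|T)$, by the chain rule.

### A.1 A Bilinear Inequality

For a bounded random vector $x\in\mathbb R^D$ and a random element $\mathcal V$, define the *predictability*
$$\pi_k(x|\mathcal V)=\mathbb E\big[\text{sum of the $k$ largest eigenvalues of }\mathbb E[xx^\top|\mathcal V]\big].$$
It equals the maximum of $\mathbb E\|Px\|^2$ over $\mathcal V$-measurable orthogonal projections $P$ of rank $k$.

**Lemma A.1.** *Let $0<\delta<1$, $D\ge\delta^{-2}$ and $1\le k\le D$. Let $Z$ be standard, let $\mathcal V=(Z,\mathcal V')$, and let $\|x\|,\|y\|\le2$. Suppose that*
$$I(Z;\mathcal V')\le\delta^2kD,\qquad I(Z;x,y|\mathcal V')\le\delta^4D,\qquad\pi_k(x|\mathcal V)\le\delta,\qquad\pi_k(y|\mathcal V)\le\delta.$$
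*Then $|\mathbb E\,x^\top Zy|\le24\delta$.*

**Proof.** Let $n=\lceil k/\delta^2\rceil\le2k/\delta^2$. Draw $(x^i,y^i)_{i\le n}$ independently from the conditional law of $(x,y)$ given $\mathcal V$, and call the whole collection $J$. By conditional independence,
$$I(Z;J)\le I(Z;\mathcal V')+nI(Z;x,y|\mathcal V')\le3\delta^2kD .$$
Put $\bar Z=\mathbb E[Z|J]$. By (F3), $\mathbb E\|\bar Z\|_F^2\le6\delta^2k$. By Jensen's inequality and (F1), $\mathbb E(\|\bar Z\|-2)_+\le D^{-1/2}\le\delta$.

Each $(Z,x^i,y^i)$ has the law of $(Z,x,y)$, so
$$\mathbb E\,x^\top Zy=\mathbb E\,\frac1n\sum_i(x^i)^\top\bar Zy^i .$$
Let $P$ and $P'$ project onto the top $k$ left and right singular vectors of $\bar Z$. Then $\|\bar Z-P\bar ZP'\|\le\|\bar Z\|_F/\sqrt k$, and therefore
$$|(x^i)^\top\bar Zy^i|\le\|Px^i\|^2+\|P'y^i\|^2+4(\|\bar Z\|-2)_++4\|\bar Z\|_F/\sqrt k .$$

Let $S=\mathbb E[xx^\top|\mathcal V]$ and $\widehat S=\frac1n\sum_ix^i(x^i)^\top$. Then $\mathbb E\|\widehat S-S\|_F\le4/\sqrt n\le4\delta/\sqrt k$. For every projection of rank $k$, $\operatorname{tr}(PS)$ is at most the sum of the $k$ largest eigenvalues of $S$. Hence
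$$\mathbb E\,\frac1n\sum_i\|Px^i\|^2\le\mathbb E\operatorname{tr}(PS)+\sqrt k\,\mathbb E\|\widehat S-S\|_F\le5\delta .$$
The same bound holds for $y$. The total is at most $(10+4+4\sqrt6)\delta\le24\delta$. ∎

### A.2 Eliminating One Turn

Under the hypotheses of Theorem 4.3, put
$$\epsilon=\sigma=Q^{-12},\qquad\delta=\epsilon^6,\qquad k=\lfloor\delta^6D/2\rfloor,\qquad\ell=\ln(100/\delta).$$
The hypotheses give $L\le1/\epsilon$, $D\ge\delta^{-11}$, and $b\le\delta^9D^2$.

A *$j$-protocol of size $(a,b)$* consists of the following objects.

- A public variable $\Pi$ that contains $U_{j+1},\dots,U_L$ and is independent of links $1,\dots,j$ and their views.
- A *hint* $\chi$ with at most $e^a$ values, which may depend arbitrarily on everything.
- Messages $m_1,\dots,m_{j-1}$, jointly taking at most $e^b$ values. Message $m_r$ is a function of $\Pi$, $\chi$, the earlier messages, and worker $n_r$'s views of links $1,\dots,j$.
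- An output $\widehat v$ in the unit ball. It is a function of $\Pi$, $\chi$, the messages, and worker $n_j$'s views of links $1,\dots,j$.

Its *value* is $\mathbb E\langle\widehat v,v_L\rangle$. A size is *admissible* if $a\le\delta^4D$ and $a+b\le\delta^2kD$.

**Lemma A.2.** *Let a $j$-protocol have size $(a,b)$ and value $\beta$. Suppose that*
$$(a',b')=\big(a+4k\ell/\delta,\ b+4D\ell/\delta\big)$$
*is admissible. If $j\ge2$, there is a $(j-1)$-protocol of size $(a',b')$ and value at least $\beta-CQ^{-2}$. If $j=1$, then $\beta\le CQ^{-2}$.*

**Proof.**

*Step 1: truncation.* Write $U=U_j$ and $A=U_L\cdots U_{j+1}$, so that $v_L=AUv_{j-1}$. Put
$$\bar A=Q^{-5}A\,\mathbb 1\{\|A\|\le Q^5\},\qquad\bar w=Q^{-5}v_{j-1}\mathbb 1\{\|v_{j-1}\|\le Q^5\}.$$
Both have norm at most $1$. By (F1) and Markov's inequality, one of the indicators vanishes with probability at most $2Q^{-4}$. Since $\mathbb E\|v_L\|^2=1$, the Cauchy–Schwarz inequality gives
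$$\mathbb E\|v_L-Q^{10}\bar AU\bar w\|\le2Q^{-2}.\tag2$$

*Step 2: layers of noise.* Let $\mathcal E=\{n_1,\dots,n_{j-1}\}\setminus\{n_j\}$. These are the speakers so far who hold a view of $U$. For $n\in\mathcal E$, let $r(n)$ be its last turn before turn $j$.

Put $S=\lceil4/\delta\rceil$ and $\Delta=\sigma^2/(S+1)$, so that $\Delta^{-1/2}\le3\epsilon^{-4}$. After enlarging the probability space, we can write $\sigma Z_{n,j}=\sqrt\Delta\sum_{i=0}^SZ_n^i$ with independent standard matrices $Z_n^i$. Define the layers
$$X_n^s=U+\sqrt\Delta\sum_{i=s}^SZ_n^i,\qquad0\le s\le S+1 .$$
The layer $X_n^0$ is the actual view, and later layers are less noisy.

*Step 3: improving two guesses.* We extend the hint and the messages in stages. Their existing components, and $\widehat v$, are never changed. After $s$ stages, the following will hold.

- The messages use the views of link $j$ only through layers $0,\dots,s$.
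- There are guesses $p$ and $q$ in the unit ball that are functions of $\Pi$ and the messages.

We start with $p=q=0$. At any stage, write
$$x=\bar A^\top(\widehat v-p),\qquad y=\bar w-q .$$
Both vectors have norm at most $2$. For $n\in\mathcal E$, let $O_n$ consist of $\Pi$, worker $n$'s views of links $1,\dots,j-1$, the layer $X_n^{s+1}$, and $Z_n^0,\dots,Z_n^{s-1}$. Put
$$\mathcal V_n'=(O_n,\chi,m_1,\dots,m_{r(n)}),\qquad\mathcal V_n=(Z_n^s,\mathcal V_n').$$
Thus $\mathcal V_n$ is what worker $n$ knows at turn $r(n)$ if it is given layers $0,\dots,s+1$. We stop if
$$\pi_k(x|\mathcal V_n)\le\delta\quad\text{and}\quad\pi_k(y|\mathcal V_n)\le\delta\qquad\text{for all }n\in\mathcal E.\tag3$$

Suppose instead that $\pi_k(x|\mathcal V_n)>\delta$ for some $n$. Choose a $\mathcal V_n$-measurable projection $P$ of rank $k$ with $\mathbb E\|Px\|^2>\delta$, together with a measurable orthonormal basis of its range. The ball of radius $2$ in $\mathbb R^i$ has a $(\delta/20)$-net with at most $e^{i\ell}$ points.

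Append to the hint the coordinates of $Px$ in this basis, rounded to the net in $\mathbb R^k$. At turn $r(n)$, worker $n$ reconstructs the vector, rounds it to the net in $\mathbb R^D$, and appends the result $g$ to its message. Then $\|g-Px\|\le\delta/10$.

Let $p'$ be the projection of $p+\bar Ag$ onto the unit ball. Since $\|\bar A\|\le1$ and $\widehat v$ lies in that ball,
$$\|\widehat v-p'\|^2\le\|\widehat v-p\|^2+\|x-g\|^2-\|x\|^2\le\|\widehat v-p\|^2-\|Px\|^2+\delta/2 .$$
We replace $p$ by $p'$. If $\pi_k(y|\mathcal V_n)>\delta$, we do the same with $y$ in place of $x$, and replace $q$ by the projection of $q+g$.

The quantity $\mathbb E\|\widehat v-p\|^2+\mathbb E\|\bar w-q\|^2$ starts at no more than $2$. Each stage lowers it by more than $\delta/2$. So (3) holds after some number $s\le4/\delta$ of stages, and the size is then at most $(a',b')$. Fix this $s$.

*Step 4: the remaining correlation is small.* We claim that
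$$|\mathbb E\langle\widehat v-p,\bar AU\bar w\rangle|\le C\epsilon.\tag4$$
The expectation equals $\mathbb E\,x^\top Uq+\mathbb E\,x^\top Uy$.

Consider the first term. If $j=1$, then $\mathcal E$ is empty and $q=0$. Otherwise $n=n_{j-1}$ belongs to $\mathcal E$, and $X_n^0q$ is $\mathcal V_n$-measurable. Using $U=X_n^0-\sigma Z_{n,j}$ and (3),
$$|\mathbb E\,x^\top Uq|\le\big(\mathbb E\|X_n^0\|^2\big)^{1/2}\sqrt\delta+2\sigma\,\mathbb E\|Z_{n,j}\|\le C\epsilon .$$

For the second term, write
$$U=Y+\Delta^{-1/2}\sum_{n\in\mathcal E}Z_n^s .$$
The matrix $Y$ has i.i.d. Gaussian entries of variance at most $(1+L/\Delta)/D\le C\epsilon^{-9}/D$. It is uncorrelated with $X_n^i$ for every $n\in\mathcal E$ and $i\le s$. Hence it is independent of the collection formed by these layers, $\Pi$, and the earlier links with their views.

Worker $n_j$ has no view of $U$, so $(x,y)$ is a function of this collection and $\chi$. Therefore $I(Y;x,y)\le a'\le\epsilon^{24}D$. By (F3),
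$$|\mathbb E\,x^\top Yy|\le4\,\mathbb E\big\|\mathbb E[Y|x,y]\big\|_F\le C\epsilon^{15/2}.$$

Now fix $n\in\mathcal E$ and put $Z=Z_n^s$. We check the hypotheses of Lemma A.1. Let $\Omega$ consist of $\Pi$, the links, and all noise matrices other than $Z$, with the noise on link $j$ split into its increments. Then $\Omega$ is independent of $Z$ and determines $O_n$. This gives $I(Z;\mathcal V_n')\le a'+b'\le\delta^2kD$. It also gives
$$I(Z;\Omega|O_n,\chi)\le I(Z;\Omega,\chi|O_n)=I(Z;\chi|\Omega)\le a'.$$

Given $O_n$, $\chi$ and the earlier messages, each message of worker $n$ is a function of $Z$. Each message of any other worker is a function of $\Omega$. Applying (F4) once per turn yields $I(Z;\Omega|\mathcal V_n')\le a'$.

Worker $n$ does not speak in turns $r(n)+1,\dots,j$, so $(x,y)$ is a function of $(\Omega,\mathcal V_n')$. Thus $I(Z;x,y|\mathcal V_n')\le a'\le\delta^4D$. Together with (3), Lemma A.1 gives $|\mathbb E\,x^\top Zy|\le24\delta$.

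Summing over the at most $L$ workers in $\mathcal E$, these terms contribute at most
$$L\Delta^{-1/2}\cdot24\delta\le72\,\epsilon^{-1}\epsilon^{-4}\epsilon^6=72\epsilon .$$
This proves (4).

*Step 5: the shorter protocol.* By (2) and (4),
$$\mathbb E\langle p,v_L\rangle\ge\beta-CQ^{10}\epsilon-4Q^{-2}\ge\beta-CQ^{-2}.$$
If $j=1$, then $p=0$ and we are done.

If $j\ge2$, add $U$ and all its noise matrices to $\Pi$. The new public variable is independent of links $1,\dots,j-1$ and their views. Worker $n_{j-1}$ computes $m_{j-1}$ privately and outputs $p$. This is the required $(j-1)$-protocol. ∎

**Remark.** Both guesses are needed. Splitting the noise into about $1/\delta$ layers costs a factor $\delta^{-1/2}$. One unpredictable vector would gain only $\delta^{1/2}$, while two gain $\delta$.

**Proof of Theorem 4.3.** The given strategy is an $L$-protocol of size $(1,b)$, with the extra bit as its hint. For large $Q$ we have $4L\ell/\delta\le\delta^{-2}$. So in $L$ applications of Lemma A.2, the size never exceeds
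$$\big(1+k\delta^{-2},\ b+D\delta^{-2}\big).$$
The first coordinate is at most $\delta^4D$. The sum of the two is at most
$$\delta^9D^2+2\delta^{-2}D\le3\delta^9D^2\le\delta^8D^2/4\le\delta^2kD .$$
So the size stays admissible, and the original value is at most $L\cdot CQ^{-2}\le C/Q$. ∎

### A.3 Reduction to Regression

We return to the construction of Section 3. Note that $M/D\le4(L+1)\le\kappa$. Assumption M2 then gives $D\ge\kappa^{999}$.

**Lemma A.3.** *For a suitable absolute constant $C_1$, there is an event $\mathcal G$, determined by the links and masks, with $\mathbb P(\mathcal G)\ge0.9$ and the following property. On $\mathcal G$, the law (1) belongs to $\mathcal P(M,\kappa)$, and its parameter satisfies $\|4\theta_L-v_L\|\le0.01$ and $\|v_L\|\ge0.9$.*

**Proof.** Let $\Phi_0$ be the restriction of $\Phi$ to blocks $0,\dots,L$, and let $W=[W_1,\dots,W_L,0]$. Then
$$\Phi=\begin{pmatrix}\Phi_0&0\\-KW&I\end{pmatrix},\qquad\Phi^{-1}=\begin{pmatrix}\Phi_0^{-1}&0\\KW\Phi_0^{-1}&I\end{pmatrix}.$$
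For $j\ge i$, block $(j,i)$ of $\Phi_0^{-1}$ is $U_j\cdots U_{i+1}$, and the other blocks vanish. So $\mathbb E\|\Phi_0^{-1}\|\le(L+1)^3$ by (F1). By (F2), $\mathbb E\|W\|\le6\sqrt L$ and $\mathbb E\|\Phi_0\|\le1+2L$. Since $W$ is independent of the links,
$$\mathbb E\|\Phi\|\le CL,\qquad\mathbb E\|\Phi^{-1}\|\le CL^4,\qquad\mathbb E\|\theta^0\|\le CL^{3/2}.$$
Also, $\|v_L\|^2$ has mean $1$ and variance $(1+2/D)^L-1$. For large $C_1$ and $\kappa_0$, the inequalities of Markov and Chebyshev show that the event
$$\mathcal G=\big\{\|\Phi\|\le G,\ \ \|\Phi^{-1}\|\le G^4,\ \ \|\theta^0\|\le G^2,\ \ 0.9\le\|v_L\|\le1.1\big\}$$
has probability at least $0.9$.

Work on $\mathcal G$, and note that $4G^{14}\le\kappa$. The regressor covariance is $\Gamma=\Lambda(\Phi^\top\Phi+\eta^2I)\Lambda/(4G^2)$. Its eigenvalues lie in $[1/(4G^{14}),1]$.

The regression coefficient of $\langle\xi_0,v_0\rangle$ on $\Phi^\top\xi+\eta z$ is
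$$\theta^\eta=(\Phi^\top\Phi+\eta^2I)^{-1}\Phi^\top\Phi\,\theta^0 .$$
It satisfies $\|\theta^\eta\|\le G^2$ and $\|\theta^\eta-\theta^0\|\le\eta^2G^{10}\le0.01$. The parameter of (1) is $\theta=\Lambda^{-1}\theta^\eta/(4G^2)$. Hence $4\theta_L=\theta_L^\eta$, the other blocks together have norm at most $1/4$, and $\|\theta\|\le1$.

Finally, the coefficient $\theta^0$ leaves the residual $-\eta\langle z,\theta^0\rangle$, and the regression residual has no larger variance. So the noise in (1) has standard deviation at most $\eta G^2/(8G^3)\le1/\kappa$. ∎

**Proof of Theorem 4.2.** Draw the instance as in Section 3 and condition on the schedule. Merge consecutive turns of the same worker, and prepend silent turns by new workers. We may then assume that there are exactly $L$ turns with $n_j\neq n_{j+1}$, and that the messages jointly take at most $e^{LB}$ values.

*The design.* For each speaker $n$, arrange the blocks $\xi_j$ and $\xi_*$ of its $\nu$ samples as the columns of matrices $\Xi_{n,j}$ and $\Xi_{n,*}$. Call the design *regular* if all these matrices have norm at most $2\sqrt M$ and each $\Xi_{n,*}$ has least singular value at least $\sqrt M/4$.

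We have $D'\ge M/2$ and $\nu\le M/8$. So by (F2), the design is irregular with probability at most $L(L+2)e^{-M/200}\le0.01$. It is independent of the links and masks. Condition on a regular design.

*A change of variables.* For each $j$, use the batch of worker $n_j$ to define
$$F_j=K^{-1}\,\Xi_{n_j,*}\big(\Xi_{n_j,*}^\top\Xi_{n_j,*}\big)^{-1}\Xi_{n_j,j}^\top .$$
Then $KF_j^\top\Xi_{n_j,*}=\Xi_{n_j,j}$ and $\|F_j\|\le8/K$. Put $R_j=(I+F_j^\top F_j)^{-1/2}$ and
$$U_j'=R_j(U_j-F_j^\top W_j),\qquad W_j'=W_j+F_jU_j .$$
Computing covariances column by column shows that $U_j'$ is standard and independent of $W_j'$. Moreover, $U_j=R_jU_j'+R_j^2F_j^\top W_j'$.

Link $j$ and its mask enter the batch of worker $n$ only through
$$U_j^\top\Xi_{n,j}+KW_j^\top\Xi_{n,*}=(U_j')^\top\Theta_{n,j}+\big(\text{a function of }W_j'\text{ and the design}\big),\tag5$$
where $\Theta_{n,j}=R_j(\Xi_{n,j}-KF_j^\top\Xi_{n,*})$. We have $\Theta_{n_j,j}=0$ and $\|\Theta_{n,j}\|\le18\sqrt M$. In (1), the matrix (5) is observed with independent $\mathcal N(0,\eta^2)$ noise in each entry.

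*Simulation.* Consider the relay problem with links $U_j'$ and $Q=\kappa$. Include the $W_j'$ in the shared randomness. For $n\ne n_j$, worker $n$ computes $X_{n,j}^\top\Theta_{n,j}$. This equals $(U_j')^\top\Theta_{n,j}$ plus a matrix with independent Gaussian rows of covariance
$$\sigma^2\Theta_{n,j}^\top\Theta_{n,j}/D\preceq324\,\kappa^{-23}I\preceq\eta^2I .$$
The worker adds independent Gaussian noise to raise this covariance to $\eta^2I$. Worker $n_j$ needs no view, because $\Theta_{n_j,j}=0$.

The workers thus generate their batches with exactly the right joint law, and they run the given protocol. The size condition of Theorem 4.3 holds, since
$$LB+D\le\kappa(B+M)\le M^2\kappa^{-999}\le D^2\kappa^{-800}.$$

*Comparing the targets.* Let $v_L'=U_L'\cdots U_1'v_0$. We have $\mathbb E[U_j^\top U_j']=(\operatorname{tr}R_j/D)\,I$, and distinct links are independent. Hence
$$\mathbb E\langle v_L,v_L'\rangle=\prod_j\frac{\operatorname{tr}R_j}D\ge1-\frac{32L}{K^2}.$$
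Both vectors have mean squared norm $1$, so $\mathbb E\|v_L-v_L'\|\le8\sqrt L/K=0.01$.

*Conclusion.* Let $\mathcal S=\mathcal G\cap\{\|\widehat\theta-\theta\|\le1/10\}$, and give its indicator to the workers as the extra bit. The last worker outputs $\widehat v=\widehat\theta_L/\|\widehat\theta_L\|$ on $\mathcal S$, and $0$ otherwise.

On $\mathcal S$, we have $\|4\widehat\theta_L-v_L\|\le0.41$ and $\|v_L\|\ge0.9$, so $\langle\widehat v,v_L\rangle\ge0.8$. For every regular design, Theorem 4.3 gives
$$0.8\,\mathbb P(\mathcal S\mid\text{design})\le\mathbb E\langle\widehat v,v_L'\rangle+0.01\le C/\kappa+0.01\le0.02 .$$
Averaging over designs and schedules yields $\mathbb P(\mathcal S)\le0.035$. Thus $\mathbb P(\mathcal S\mid\mathcal G)<1/10$. Some instance in $\mathcal G$ therefore has success probability at most $1/10$, and by Lemma A.3 it lies in $\mathcal P(M,\kappa)$. ∎

**Proof of Theorem 4.1.** Divide time into intervals of $\lfloor\nu/N\rfloor\ge\nu/(2N)$ steps, and assign the samples of the $r$-th interval to a virtual worker $r$. This worker receives the state of the network, simulates the interval, and broadcasts the new state. The last virtual worker outputs the estimate.

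If $Nt\le L\nu/2$, this is a protocol with at most $L$ turns, and Theorem 4.2 applies. Since $L\nu/2\ge cM\kappa^{1/14}$, the theorem follows. ∎
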